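\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RU}{\mathrm U}
\newcommand{\rk}{\mathrm k}
\newcommand{\rc}{\mathrm c}
\newcommand{\oL}{\operatorname{L}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\BN}{\mathbb N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CV}{\mathcal V}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CX}{\mathcal X}
\newcommand{\SM}{\mathscr M}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
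\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Modular symbols and nonvanishing]{Modular symbols and nonvanishing of Rankin-Selberg central values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi_{n+1}$ and $\Pi_n$ be conjugate self-dual cohomological cuspidal representations of $\GL_{n+1}$ and $\GL_n$ over an imaginary quadratic field, with interlacing weights. Assuming ordinarity and irreducibility at one split prime, we show that $\oL(\frac12,\Pi_{n+1}\times\Pi_n\times\chi)\neq0$ for infinitely many finite order Hecke characters $\chi$. The weights may be zero, in which case the centre is the only critical point. As applications, the Rankin-Selberg $p$-adic L-functions of such pairs are nonzero for a suitable ramification type, and $\Sym^n\mathscr E\times\Sym^{n-1}\mathscr E'$ has nonvanishing twists for any two geometrically non-isogenous elliptic curves over $\Q$ without complex multiplication. The proof compares modular symbols for general linear groups with endoscopic periods for the definite group $\RU_{2n+1}\times\RU_{2n}$, at a $p$-adic weight which is not dominant.
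\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A $p$-adic L-function is of little use until one knows that it is not the zero function. When the complex L-function has a critical point away from the centre, this follows from nonvanishing in the half plane $\mathrm{Re}(s)\geq1$. When the centre is the only critical point, one has to find a twist with nonzero central value. Moment methods achieve this only in very small degree.

In \cite{LS}, D. Liu and B. Sun construct nearly ordinary Rankin-Selberg $p$-adic L-functions from modular symbols on relative completed cohomology. Their basic example, $\Sym^n\mathscr E\times\Sym^{n-1}\mathscr E'$ for two elliptic curves, has weight zero. It therefore falls under the second case, and the construction leaves open whether the resulting functions all vanish. In this paper we prove that over imaginary quadratic fields they do not, in every rank.

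\subsection{Some notations}

Fix an odd prime $p$ and an isomorphism $\C\cong\overline\Q_p$, so that complex numbers have a $p$-adic norm $\abs{\,\cdot\,}_p$. Let $E$ be a sufficiently large finite extension of $\Q_p$, with ring of integers $\CO$. Algebraic Hecke characters are identified with their $p$-adic Galois characters, in such a way that $\abs{\,\cdot\,}$ is the cyclotomic character $\epsilon$. All L-functions are complete and have centre $\frac12$. A superscript $S$ removes the factors at a set $S$ of finite places.

Let $\rk\subset\C$ be an imaginary quadratic field in which $p$ splits. The letter $L$ denotes a finite abelian extension of $\Q$ that contains $\rk$ and in which $p$ splits completely. Write $L^+$ for its real subfield, $G_L$ for its absolute Galois group, and $\rc$ for complex conjugation. Every embedding $v:L\to\C$ over $\rk$ gives a complex place, as well as a place $w(v)$ above $p$.

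\begin{dfn}
(a) A \emph{parameter} of rank $m$ over $L$ is a representation $A$ of $\GL_m(\A_L)$ which is an isobaric sum of conjugate self-dual cuspidal representations, such that each $A_v$ is induced from characters $(z/\bar z)^{a_{v,i}}$ with $a_{v,1}>\dots>a_{v,m}$. The \emph{exponents} $a_{v,i}$ are required to lie all in $\Z$ or all in $\frac12+\Z$.

\noindent (b) It is \emph{ordinary} if each $A_{w(v)}$ is a principal series representation induced from characters $\xi_1,\dots,\xi_m$ of $\Q_p^\times$ with $\abs{\xi_i(p)}_p=p^{a_{v,i}}$.
\end{dfn}

We write $r(A)$ for the $p$-adic representation of $G_L$ attached to $A$ (see Section \ref{ssec:par}).

\subsection{Main results}

\begin{thm}\label{main}
Let $n\geq2$, and let $\Pi_{n+1}$ and $\Pi_n$ be regular algebraic conjugate self-dual cuspidal representations of $\GL_{n+1}(\A_\rk)$ and $\GL_n(\A_\rk)$. Assume that
\begin{enumerate}
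\item[(a)] the exponents $a_0,\dots,a_n$ of $\Pi_{n+1}$ and $b_1,\dots,b_n$ of $\Pi_n^\vee$ satisfy
\[a_0>b_1>a_1>\dots>b_n>a_n;\]
\item[(b)] $\Pi_{n+1}$ and $\Pi_n$ are unramified at $p$ and ordinary;
\item[(c)] $r(\Pi_{n+1})\otimes r(\Pi_n)$ is irreducible on $\mathrm{Gal}(\overline\Q/\Q^{\rm ab})$.
\end{enumerate}
Then there are infinitely many finite order Hecke characters $\chi$ of $\rk$, with bounded conductor away from $p$, such that
\[
\oL(\tfrac12,\Pi_{n+1}\times\Pi_n\times\chi)\neq0.
\]
\end{thm}

Condition (a) says that the trivial character is balanced in the sense of \cite{LS}. It always holds in weight zero.

\begin{cor}\label{cor1}
Let $\Pi=\Pi_{n+1}\boxtimes\Pi_n$ be as in Theorem \ref{main}. Let $\ell$ be any prime at which $\Pi$ is unramified and has a nearly ordinary refinement. Then the $\ell$-adic L-function $\mathscr L_\Pi$ of \cite{LS} is nonzero for some ramification type $\varepsilon$.
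\end{cor}

\begin{cor}\label{cor2}
Let $\mathscr E$ and $\mathscr E'$ be elliptic curves over $\Q$ without complex multiplication that are not isogenous over $\overline\Q$. For every $n\geq2$ and every imaginary quadratic field $\rk$, there are infinitely many finite order Hecke characters $\chi$ of $\rk$ for which the L-function of $\Sym^n\mathscr E_\rk\times\Sym^{n-1}\mathscr E'_\rk\times\chi$ does not vanish at its centre.
\end{cor}

\begin{rem}
We do not control the ramification type, and the characters $\chi$ are not shown to be anticyclotomic or to come from $\Q$. In particular, the nonvanishing of $\mathscr L_\Pi$ for trivial $\varepsilon$ is not proved here. Like the unitary example of \cite{LS}, our argument uses the endoscopic classification for unitary groups \cite{Mok,KMSW}.
\end{rem}

\subsection{Comparison of modular symbols}

We deform $\pi=\Pi_{n+1}$ and a twist $\pi'$ of $\Pi_n^\vee$ in Hida families. At very regular weights the value $\oL(1,\pi\times\pi'^\vee)$ plays two roles. It is a critical value, hence a modular symbol for $\GL_{n+1}\times\GL_n$. It is also a factor of the adjoint L-value of $\pi\boxplus\pi'$, so it occurs in the \emph{denominator} of the Ichino-Ikeda formula for $\RU_{2n+1}\times\RU_{2n}$. Let the weight tend $p$-adically to the original one. If the normalized unitary period stays bounded and the numerator stays away from zero, then the modular symbol cannot tend to zero.

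The limiting weight is not dominant for $\RU_{2n+1}$. The period is nevertheless bounded there if a Selmer group vanishes, and this can be arranged by a tame twist. To control the numerator we build the representation of $\RU_{2n}$ from Hecke characters, so that only standard L-values of $\pi$ and $\pi'$ appear. A suitable grouping of these characters makes all remaining adjoint L-values and all Whittaker periods cancel; see \eqref{key}.

\subsection{Historical remarks}

Analytic methods give nonvanishing character twists for $\GL_2$ \cite{Ro}, and over $\Q$ up to degree four \cite{RY}. The L-functions above have degree $n(n+1)$ over $\rk$. Nonvanishing in arbitrary rank was deduced from $p$-adic L-functions by Januszewski \cite{Jan} for $\GL_{n+1}\times\GL_n$, and by Dimitrov, Januszewski and Raghuram \cite{DJR} for $\GL_{2n}$. For a fixed representation both arguments need a second critical point. We know of no earlier result for a general pair of weight zero with $n\geq2$.

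Several ideas are borrowed. Extracting one factor of an adjoint L-value from the congruences of a special component of a Hida family goes back to Hida and Tilouine \cite{HT}. Grobner, Harris and Lin \cite{GHL} combine the Ichino-Ikeda formula with Rankin-Selberg modular symbols to prove period relations. The auxiliary Section \ref{sec:st} follows the method of Ribet as developed by Bella\"iche and Chenevier \cite{BC} and by Skinner and Urban \cite{SU}. Its starting point, that a central zero makes a theta series cuspidal, appears in \cite{BS}. Lowering Selmer ranks by tame twists is due to Mazur and Rubin \cite{MR}. Modular symbols in Hida families are constructed in \cite{Jan,LRZ}.

Section \ref{sec:sel} contains the Galois theoretic preparations, and Section \ref{sec:st} treats standard L-functions. Sections \ref{sec:fam} and \ref{sec:ms} study nearly ordinary families and their modular symbols. The main results are proved in Section \ref{sec:pf}.

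\section{Parameters and Selmer groups}\label{sec:sel}

\subsection{Admissible fields}\label{ssec:par}

A finite place of $L$ is called split or inert according to its behaviour over $L^+$.

\begin{dfn}
The field $L$ is \emph{admissible} if $[L^+:\Q]$ is even and all places dividing $2\,\mathrm{disc}(L)$ are split.
\end{dfn}

\begin{lem}\label{fields}
(a) For every finite set $T$ of primes there is an admissible field $K$ whose places above $T$ are split.

\noindent (b) Such a field has, for every $m\geq1$, an admissible cyclic extension of degree $m$ that is unramified at the inert places of $K$.

\noindent (c) An admissible field has a parameter of rank one with any prescribed exponents that is unramified at $p$ and at the inert places.
\end{lem}

\begin{proof}
(a) Let $D$ be the discriminant of $\rk$. Take a prime $q\equiv-1$ modulo $8Dp\prod_{\ell\in T}\ell$, and a prime $q'\equiv1\pmod{4Dp}$ which is not a square modulo $q$. Put $K:=\rk(\sqrt{-q},\sqrt{q'})$. The prime $q$ splits in $\Q(\sqrt{Dq'})$, the prime $q'$ splits in $\rk$, and the other relevant primes split in $\Q(\sqrt{-q})$.

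(b) Adjoin the subfield of degree $m$ of $\Q(\mu_{q''})$, where $q''$ splits completely in $K(\mu_{2m},p^{1/m})$.

(c) Prescribe the character on $\A_{L^+}^\times L_\infty^\times U$, taking it trivial on the group $U$ of unit ideles congruent to $1$ modulo a large completely split prime. If $x\in L^\times$ lies in this product, then $x/\bar x$ is a root of unity congruent to $1$, so $x\in L^+$. Hence the character extends to the idele class group.
\end{proof}

We recall three facts about a parameter $A$ of rank $m$.

First, $A$ is tempered. Put $e=0$ or $\frac12$ according as its exponents are integers or not. Then $r(A)$ corresponds to $A\otimes\abs{\,\cdot\,}^e$ at all finite places away from $p$, where it is pure of weight $-2e$ \cite{Ca}. If $A$ is ordinary, then at $w(v)$ it has a stable flag $\Fil_1\subset\dots\subset\Fil_m$ with graded characters
\begin{equation}\label{flag}
x\mapsto\xi_i(x)\abs{x}^e\,x^{a_{v,i}+e}\qquad(x\in\Q_p^\times),
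\end{equation}
and it has the dual flag at the conjugate place \cite{Ge}.

Second, fix a parameter $\mu$ of rank one over $\rk$ with exponent $\frac12$ that is unramified at $p$. One of $A$ and $A\otimes\mu$ is regular algebraic. Whenever $A$ is placed on a unitary group or in cohomology we mean that one, and we suppress $\mu$ from the notation. Let $\RU_m$ be the unitary group of the standard positive definite hermitian form over $\rk$. Suppose that $L$ is admissible and $A$ is unramified at the inert places. Suppose also that $A$ is cuspidal, or that the exponents of each cuspidal summand are independent of $v$. Then $A$ is the base change of a unique automorphic representation of $\RU_m(\A_{L^+})$ that is spherical at the inert places, and this representation has multiplicity one. Indeed, in the multiplicity formula \cite[Theorem 1.7.1]{KMSW} the finite places contribute trivial characters, and the even number of real places all contribute the same quadratic character.

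Third, suppose that $L$ is admissible, $e=\frac12$, and $A$ is unramified at the inert places. The \emph{signature} of $A$ is $\mathbf r=(r_v)$, where $r_v$ is the number of positive exponents at $v$. Then
\begin{equation}\label{sign}
\varepsilon(\tfrac12,A)=(-1)^{\sum_vr_v}.
\end{equation}
To see this, use the additive character $x\mapsto\psi_\Q(\mathrm{Tr}_{L/\Q}(x/\sqrt D))$. It is trivial on $\A_{L^+}$ and unramified at the inert places. So the finite places contribute $1$, and the complex places give \eqref{sign} because $[L^+:\Q]$ is even.

\subsection{Selmer groups}

\begin{dfn}
A \emph{Greenberg representation} is a representation $W$ of $G_L$ over $E$, together with $G_{L_w}$-stable subspaces $W_w^+$ for $w\mid p$. We require that $W$ is unramified almost everywhere, Hodge-Tate at $p$, and pure of one weight $\geq-1$ at all finite places away from $p$. It is \emph{generic} if neither $1$ nor $\epsilon$ is a subquotient of $W|_{G_{L_w}}$ for any $w\mid p$.
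\end{dfn}

For a large finite set $S$ of places, put
\[
\Sel(W):=\ker\Big(\oH^1(G_{L,S},W)\to\bigoplus_{w\mid p}\oH^1(L_w,W/W_w^+)\Big).
\]
By purity all classes are unramified away from $p$, so this is independent of $S$. Let $\Sel^*(W)\subset\oH^1(G_{L,S},W^\vee(1))$ consist of the classes that come from $(W/W^+_w)^\vee(1)$ at each $w\mid p$ and vanish at the other places in $S$. For generic $W$, Poitou-Tate duality gives
\begin{equation}\label{euler}
\dim\Sel^*(W)-\dim\Sel(W)=d(W):=[L^+:\Q]\dim W-\sum_{w\mid p}\dim W_w^+.
\end{equation}
Moreover $\Sel(W)$ is then $\oH^1$ of the Selmer complex, that is, of the fibre of
\[
R\Gamma(G_{L,S},W)\to\bigoplus_{w\mid p}R\Gamma(L_w,W/W_w^+).
\]
For arbitrary $W$ it is a quotient of this $\oH^1$. Selmer complexes of lattices and of their deformations are perfect and commute with base change \cite{Ne}.

Let $\Gamma_L$ be the Galois group of the anticyclotomic $\Z_p^{[L^+:\Q]}$-extension of $L$. It has algebraic characters with any given integral exponents, and those with given exponents are Zariski dense. Fix a character $\phi$ of $\Gamma_\rk$ with exponent $1$. Semicontinuity for perfect complexes gives the following.

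\begin{lem}\label{semi}
If $W$ is generic and $\Sel(W)=0$, then there is $f\in\CO[[\Gamma_L]]$, nonzero at the trivial character, such that $\Sel(W\nu)=0$ for all algebraic characters $\nu$ of $\Gamma_L$ with $f(\nu)\neq0$.
\end{lem}

\subsection{Tame twists}

Let $\CX_L$ be the group of characters $\chi_0/\chi_0^\rc$, where $\chi_0$ has $p$-power order, is trivial at the places above $p$, and is ramified only above primes that split completely in $L$.

\begin{prp}\label{twist}
Let $W_1,W_2,\dots$ be finitely many absolutely irreducible Greenberg representations. Assume that $d(W_i)\geq0$, with strict inequality when $W_i$ has weight $-1$. Then for all but finitely many $j\in\Z$ there is $\chi\in\CX_L$ such that every $W_i\phi^j\chi$ is generic and has zero Selmer group.
\end{prp}

\begin{proof}
Let $M$ be generated over $L$ by all $p$-power roots of its elements. The abelianization of $\mathrm{Gal}(M/L)$ is an extension of the cyclotomic group by a group of finite exponent. So there is $g_0\in G_M$ with $\phi(g_0)$ of infinite order. Replace each $W_i$ by $W_i\phi^j$. For all but finitely many $j$, every finite order twist $W$ of every $W_i$ then has the following properties:
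\begin{itemize}
\item $W$ is generic;
\item no eigenvalue of $g_0$ on $W\oplus W^\rc$ is a root of unity;
\item neither $W$ nor $W^{\rc\vee}(1)$ is isomorphic to $W^\rc$ or to $W^\vee(1)$.
\end{itemize}
The first and third are seen on the Hodge-Tate weights. After a further twist we assume that $\sum_i\dim\Sel(W_i)$ is minimal among all twists by $\CX_L$. Suppose that $\Sel(W)\neq0$ for $W:=W_1$. Take $S$ stable under $\rc$ and with trivial $S$-class group.

\emph{Step 1: an element of $G_M$.} By \eqref{euler} there are cocycles $x$ and $y$ with nonzero classes in $\Sel(W)$ and $\Sel^*(W)$. Write $x^\rc(g):=x(\rc g\rc)$, and likewise for other cochains. An isomorphism $W\cong W^{\rc\vee}(1)$ can exist only in weight $-1$. In that case $\dim\Sel^*(W)\geq2$, and we choose $y$ so that the classes of $x$ and $y^\rc$ are linearly independent.

All local invariants of $x\cup y\in\oH^2(G_{L,S},E(1))$ vanish. Hence $x\cup y=\mathrm dz$ for a cochain $z$. For $g\in G_M$ such that $g-1$ is invertible on $W$, define
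\[
\mathrm{ht}(g):=z(g)+\la x(g),\,g(g-1)^{-1}y(g)\ra.
\]
Let $G'$ be the common kernel of $\epsilon$ and all the $W_i$ and $W_i^\rc$. The Lie algebra of $G_L/G'$ is reductive, and it has no invariants on the semisimple module
\[
Z:=W\oplus W^\vee(1)\oplus W^\rc\oplus W^{\rc\vee}(1).
\]
Thus $\oH^1(G_L/G',Z)=0$. The values of $(x,y,x^\rc,y^\rc)$ on $G'$ span a submodule of $Z$. Our four classes are linearly independent in each isotypic part, so this submodule is $Z$. For $u,u'\in G'$ we have $[u,u']\in G_M$ and
\[
z([u,u'])=\la x(u'),y(u)\ra-\la x(u),y(u')\ra,
\]
and similarly for $z^\rc$. We may therefore choose a commutator $\kappa=[u,u']$ with $z(\kappa)\neq\pm z^\rc(\kappa)$. Since $\mathrm{ht}(g_0\kappa^i)=\mathrm{ht}(g_0)+iz(\kappa)$, some $g=g_0\kappa^i$ satisfies
\begin{equation}\label{ht}
\mathrm{ht}(g)\neq\pm\,\mathrm{ht}(\rc g\rc).
\end{equation}
Fix lattices $T_i\subset W_i$. After scaling, $x$, $y$, $z$, the local conditions on $x$ and $y$, and the vectors $(g'-1)^{-1}y(g')$ for $g'\in\{g,\rc g\rc\}$ are all integral.

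\emph{Step 2: lifting the class $x$.} Let $k$ be a large integer. Choose a place $\lambda\notin S$ of degree one whose Frobenius element is very close to $g$. Then $\lambda$ splits in $L(\mu_{p^k},(\CO_{L,S}^\times)^{1/p^k})$. By class field theory there is a homomorphism $a_0:G_L\to\Z/p^k$ that is totally ramified at $\lambda$, unramified elsewhere, and zero at the places in $S$. Put $a:=a_0-a_0^\rc$ and $R:=\CO[\Z/p^k]$, on which $G_L$ acts through $a$.

Represent the Selmer complex of $T_i\otimes R$, for the set $S\cup\{\lambda,\bar\lambda\}$, by finite free $R$-modules, with differential $\partial_i$ in degree one. Let $\rho_i$ be the rank of $\partial_i$ at the trivial character. Adding $\lambda$ and $\bar\lambda$ to $S$ changes the cohomology at that character by modules of bounded length, because $g-1$ is invertible on $W_i\oplus W_i^\rc$. So the torsion in $\oH^2$ is bounded independently of $k$. Hence $\partial_i$ has a minor $\delta_i$ of size $\rho_i$ whose value at the trivial character has bounded valuation.

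Put $\delta:=\prod_{i\geq2}\delta_i$. At a character of $\Z/p^k$ where $\delta\neq0$, the Selmer groups with $i\geq2$ do not grow. By minimality the first one does not shrink, so $\partial_1$ has rank at most $\rho_1$ there. As $R$ is reduced, $\delta$ annihilates all minors of $\partial_1$ of size $\rho_1+1$. By Cramer's rule $\beta x$ lifts to a Selmer class for $T_1\otimes R$, where $\beta\in\CO$ is the value of $\delta\delta_1$ at the trivial character. Push this class to the dual numbers over $\CO/p^k$. We obtain a cochain $x_1$ with values in $T_1/p^k$ such that
\[
\mathrm dx_1=-\beta\,a\cup x.
\]
At each place in $S$ it is a cocycle satisfying the Selmer condition.

\emph{Step 3: reciprocity.} The cochain $x_1\cup y-\beta\,a\cup z$ is a $2$-cocycle with values in $(\CO/p^k)(1)$, so its local invariants add up to zero. Those at $S$ vanish, since there $a=0$ and the local conditions are orthogonal. At $\lambda$ write $y=\mathrm dy_0$. The cocycle is then cohomologous to $-\beta\,a\cup(z+x\cup y_0)$. Here $z+x\cup y_0$ is the unramified homomorphism that sends Frobenius to $\mathrm{ht}(g)$. So the invariant at $\lambda$ is $u\beta\,\mathrm{ht}(g)$ for a unit $u$. Since $a^\rc=-a$, transport of structure shows that the invariant at $\bar\lambda$ is $\pm u\beta\,\mathrm{ht}(\rc g\rc)$. Therefore
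\[
\beta\,(\mathrm{ht}(g)\pm\mathrm{ht}(\rc g\rc))\equiv0\pmod{p^k}.
\]
The valuation of $\beta$ is bounded, so for large $k$ this contradicts \eqref{ht}.
\end{proof}

\subsection{Ordinary extensions}

\begin{lem}\label{ribet}
Let $\CV$ be a generically irreducible family of representations of $G_{L,S}$ over a smooth affinoid curve, and let $o$ be a point at which it is reducible. Assume that for each $w\mid p$ the generic fibre has a $G_{L_w}$-stable full flag whose graded characters are pairwise distinct at $o$. Let $X$ be a constituent of $\CV_o$. Then for another constituent $Y$, the fibre of some lattice has a subquotient which is a nonsplit extension of $Y$ by $X$. At each $w\mid p$ its class comes from the subspace of filtered maps in $\Hom(Y,X)$. Here $X$ and $Y$ are filtered according to the positions of their local characters in the flag.
\end{lem}

\begin{proof}
The constituents of $\CV_o$ are pairwise distinct. So over the local ring at $o$ there is a lattice whose fibre has socle $X$ (see \cite[Section 1.5]{BC}). Take a submodule of length two in this fibre. The flag induces a stable filtration on it, and hence on $X$ and $Y$. These are the stated filtrations, because the local characters are distinct. A filtered linear section of the map onto $Y$ gives a cocycle whose values on $G_{L_w}$ are filtered maps.
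\end{proof}

\section{Standard L-functions}\label{sec:st}

In this section $L$ is admissible. We call a parameter $A$ over $L$ \emph{standard} if it is cuspidal and ordinary of rank $m\geq2$, it has half-integral exponents, it is unramified at the inert places, and $r(A)$ is irreducible. Let $\mathbf r=(r_v)$ with $0\leq r_v\leq m$. For any twist of $r(A)$, write $\Sel_{\mathbf r}$ for the Selmer group defined by $\Fil_{r_v}$ at $w(v)$ and by $\Fil_{m-r_v}$ at the conjugate place.

\subsection{A cuspidal theta lift}

The \emph{shifted weight} of a lowest weight module of $\RU(a,b)$ is $\kappa+\rho_c-\rho_n$, where $\kappa$ is the highest weight of its lowest $K$-type. For a holomorphic discrete series this is the Harish-Chandra parameter. Fix an inert place $v_0$.

\begin{lem}\label{theta}
Let $A$ be standard of signature $\mathbf r$, with $\oL(\frac12,A)=0$. Then there is a holomorphic cuspidal representation $\Theta$ of a unitary group of signatures $(r_v+1,m-r_v+1)$ such that
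\begin{itemize}
\item at every split place $u$, $\Theta_u$ is induced from $A_u\boxtimes1_{\GL_2}$;
\item at every inert place other than $v_0$, $\Theta$ is spherical;
\item the shifted weight at $v$ is
\begin{equation}\label{shift}
(a_{v,1},\dots,a_{v,r_v},-\tfrac12;\ \tfrac12,a_{v,r_v+1},\dots,a_{v,m}).
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
Choose a hermitian space $V_0$ of signatures $(r_v,m-r_v)$ that has a self-dual lattice at every inert place other than $v_0$. Let $V_1$ be its sum with a hyperbolic plane. Descend $A$ to $\RU_m$ and consider its theta lifts to the Witt tower of $V_0$.

The lifts below $V_0$ vanish, because $A$ is generic at a split place. The lift to $V_0$ vanishes by the Rallis inner product formula \cite{Ya}, since $\oL(\frac12,A)=0$. So the lift $\Theta$ to $V_1$ is cuspidal. By \cite[Theorem 1.2]{GQT} its inner product is $\oL(\frac32,A)\neq0$ times a product of normalized local integrals.

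At a finite place the local integral is nonzero exactly when the local lift is nonzero \cite[Section 11]{GQT}. The same is true at a real place by Schur orthogonality, since $\RU_m(\mathbb R)$ is compact. At the split places the lift is nonzero and as stated by \cite{Mi}. At the inert places, a tempered unramified representation first occurs in dimensions $m$ and $m+2$ in the two towers \cite{AG}, and its lift is spherical when all data are unramified. At a real place, write the highest weight of the representation of $\RU_m(\mathbb R)$ as $(\alpha,-\beta)+r_v-\frac m2$, with $\alpha$ of length $r_v$. The entries of $\alpha$ and $\beta$ are nonnegative. By \cite{KV} the lift is the lowest weight module with lowest $K$-type $(\alpha,0;0,-\beta)+(\frac m2;-\frac m2)$. This gives \eqref{shift}.
\end{proof}

\subsection{Central zeros and Selmer classes}

\begin{prp}\label{conv}
Let $A$ be standard of signature $\mathbf r$, and put $W:=r(A)$. If $\Sel_{\mathbf r}(W)$ and $\Sel_{\mathbf r}(W(-1))$ both vanish, then $\oL(\frac12,A)\neq0$.
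\end{prp}

\begin{proof}
Suppose that $\oL(\frac12,A)=0$, and let $\Theta$ be as in Lemma \ref{theta}. Its Hecke eigenvalues are those of $W\oplus1\oplus\epsilon$.

Hida's operators at $p$ are normalized by powers of $p$ whose exponents are affine functions of the weight. Hence the usual criterion for ordinarity is valid for every shifted weight $(\lambda_{v,i})$, regular or not. It requires that the normalized Jacquet module at $w(v)$ contains a character $(\xi'_i)$ with $\abs{\xi_i'(p)}_p=p^{\lambda_{v,i}}$. The Jacquet module of $1_{\GL_2}$ is $(\abs{\,\cdot\,}^{-1/2},\abs{\,\cdot\,}^{1/2})$. So that of $\Theta_{w(v)}$ contains
\[
(\xi_1,\dots,\xi_{r_v},\abs{\,\cdot\,}^{-1/2},\abs{\,\cdot\,}^{1/2},\xi_{r_v+1},\dots,\xi_m),
\]
and $\Theta$ is ordinary by \eqref{shift}.

Let $u\nmid p$ be a split place where $A$ ramifies. By \cite{SZ}, the tempered representation $A_u\boxplus1\boxplus1$ contains a $\GL_{m+2}(\CO_u)$-type $\varsigma_u$ with the following property: every tempered representation containing $\varsigma_u$ has the same inertial class, and has monodromy of rank at most that of $A_u$. In particular $\varsigma_u$ does not occur in $A_u\boxplus\mathrm{St}_2$. It therefore occurs in $\Theta_u$.

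We now apply Hida's theorem \cite{Hi02}; see also \cite[Section 7]{EHLS}. It states that the ordinary $p$-adic cusp forms form a finite projective module over the weight algebra, that this module accounts for the ordinary holomorphic cusp forms of every weight, and that it specializes to classical forms on a Zariski dense set of very regular weights. Take hyperspecial level at the inert places other than $v_0$, and the $\varsigma_u$-isotypic part at the ramified split places. We get an irreducible family through the point $o$ of $\Theta$ that dominates a component of weight space. Its very regular classical points have tempered base change.

Let $\CV$ be the generic semisimple Galois representation of this family. From the classical points it inherits its conjugate self-duality, the bounds on ramification, and flags interpolating \eqref{flag}. At $o$ the graded characters at $w(v)$ are, in order, those of $\Fil_{r_v}W$, then $1$, then $\epsilon$, then those of $W/\Fil_{r_v}W$. The same pattern holds at the conjugate place. These characters are pairwise distinct, by their Hodge-Tate and Frobenius weights. After restriction to a sufficiently general curve through $o$, Lemma \ref{ribet} applies to the irreducible summands of $\CV$.

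Let $\CV_1$ be the summand whose specialization contains $W$. If it has rank greater than $m$, then Lemma \ref{ribet} with $X=W$ gives a nonzero class in $\Sel_{\mathbf r}(W)$ or in $\Sel_{\mathbf r}(W(-1))$. This is excluded. So $\CV=\CV_1\oplus\CV_2$, where $\CV_2$ specializes to $1\oplus\epsilon$.

Suppose that $\CV_2$ is a sum of two characters. Conjugate duality exchanges them, since it does so at $o$. At a classical point they are algebraic and pure of weight $-1$, so they have the same Hodge-Tate weights. This contradicts regularity. Thus $\CV_2$ is irreducible.

At a split place $u\nmid p$, the rank of the monodromy of $\CV_1$ is at least that of $W$ by semicontinuity, while that of $\CV$ is at most that of $W$. So $\CV_2$ has no monodromy. The inertial type is constant in the family, hence $\CV_2$ is unramified at $u$. Lemma \ref{ribet} with $X=\epsilon$ now gives a nonzero class in $\oH^1(L,E(1))$ that is unramified outside $pv_0$ and trivial at every place above $p$. It is an element of $\CO_L[1/v_0]^\times\otimes E$ all of whose $p$-adic logarithms vanish. Taking the norm to $\Q$, we see that its valuation at $v_0$ is zero. This contradicts Leopoldt's conjecture for the abelian field $L$, which is a theorem of Brumer \cite{Br}.
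\end{proof}

\subsection{Anticyclotomic twists}

\begin{prp}\label{std}
Let $A_1$ and $A_2$ be standard parameters, each having a signature with $\sum_vr_v$ even. Then there is $\chi\in\CX_L$ such that $\oL(\frac12,A_i\otimes\chi\nu)\neq0$ for $i=1,2$ and all but finitely many finite order characters $\nu$ of $\Gamma_\rk$.
\end{prp}

\begin{proof}
Let $A$ be either parameter, with signature $\mathbf r$, and put $W:=r(A)$. Choose $\mathbf r'$ differing from $\mathbf r$ by $\pm1$ at exactly one embedding. Write $\Sel_\cap$ and $\Sel_+$ for the groups defined by the intersection and by the sum of the two systems of subspaces. The intersection has $d=1$. By Proposition \ref{twist} there is $\vartheta=\phi^j\chi$, the same for both parameters, such that
\[
\Sel_\cap(W\vartheta)=\Sel_{\mathbf r}(W\vartheta(-1))=\Sel_{\mathbf r'}(W\vartheta(-1))=0.
\]
Conjugate duality identifies $\Sel_\cap^*(W\vartheta)$ with $\Sel_+(W\vartheta)$, which is thus a line by \eqref{euler}. It contains $\Sel_{\mathbf r}(W\vartheta)$ and $\Sel_{\mathbf r'}(W\vartheta)$, and these intersect in zero. So one of them vanishes.

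Suppose that $\Sel_{\mathbf r'}(W\vartheta)=0$. By Lemma \ref{semi} there is an algebraic character $\nu$ of $\Gamma_L$ such that $A\otimes\chi\nu$ has signature $\mathbf r'$ and satisfies the hypothesis of Proposition \ref{conv}. But its central value is zero by \eqref{sign}, a contradiction. Hence $\Sel_{\mathbf r}(W\vartheta)=0$. We conclude by Lemma \ref{semi}, restricted to the characters of $\Gamma_\rk$, and Proposition \ref{conv}.
\end{proof}

\section{Nearly ordinary families}\label{sec:fam}

Fix an admissible field $K$. We treat two cases in parallel. In the \emph{linear case} $\mathsf G_m:=\mathrm{Res}_{K/\Q}\GL_m$, and cohomology is taken in the bottom degree $[K^+:\Q]\,m(m-1)/2$. In the \emph{unitary case} $\mathsf G_m:=\mathrm{Res}_{K^+/\Q}\RU_m$, and cohomology is taken in degree zero.

\subsection{Cohomology with values in measures}

Let $\mathsf G$ be such a group, or a product of two of them. Then $\mathsf G(\Q_p)$ is a product of general linear groups over $\Q_p$. Let $G_0\supset B_0$ be the $\Z_p$-points of this product and of its upper triangular Borel subgroup. For a continuous character $\kappa$ of the diagonal torus of $B_0$, let $\CD_\kappa$ be the dual of the space of continuous functions on $G_0$ with $f(gb)=\kappa(b)f(g)$. Write $\oH(\kappa)$ for the ordinary part of the compactly supported cohomology of $\CD_\kappa$, with level $G_0$ at $p$.

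We let $\kappa_t=\kappa_0\kappa_1^t$ vary over the disc $\abs t_p\leq\abs h_p$. Here $\kappa_0$ and $\kappa_1$ are algebraic, and $h$ is $p-1$ times a power of $p$ that we enlarge as needed. We use two facts from Hida theory \cite{Hi95,Ge,KT,LRZ}.
\begin{itemize}
\item The groups $\oH(\kappa_t)$ are the cohomology groups of the fibres of a perfect complex on the disc, compatibly with the Hecke operators. In the unitary case this complex is a free module $\mathcal M$ in degree zero.
\item For dominant algebraic $\kappa$, with irreducible representation $V_\kappa$, integration of locally algebraic functions identifies $\oH(\kappa)$ with the nearly ordinary part of the classical cohomology of $V_\kappa$ at Iwahori level. Equivalently, its elements are the $B_0$-invariant nearly ordinary vectors in the formal completion of \cite{LS}.
\end{itemize}
For dominant algebraic $\kappa$, fix a highest weight vector $v_\kappa$. Integrating $g\mapsto gv_\kappa$ sends $\Phi\in\oH(\kappa)$ to a classical class $\Phi^{\rm sph}$ of level $G_0$.

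\subsection{Families of parameters}

\begin{dfn}
A \emph{block} is a cuspidal ordinary parameter $A$ over $K$ that is unramified at $p$ and at the inert places, has exponents $a_i$ independent of $v$, and has $r(A)$ irreducible.
\end{dfn}

The tame level is always hyperspecial at the inert places and is the level of the newvector at the split places.

\begin{lem}\label{fam}
Let $A$ be a block and let $e_1>\dots>e_m$ be integers. There is an analytic system of Hecke eigenvalues on a disc which at each $t\in h\BN$ belongs to a block $A_t$ with exponents $a_i+te_i$, and $A_0=A$. At every split place away from $p$, $A_t$ is induced from unramified twists of fixed discrete series representations, and the twisting parameters depend $p$-adically continuously on $t$.
\end{lem}

\begin{proof}
Use the unitary case. The generalized eigenspace of $A$ in the fibre of $\mathcal M$ at $0$ is a line. This follows from multiplicity one and the uniqueness of the newvector and of the ordinary refinement. So over a small disc $\mathcal M$ has a Hecke stable direct summand of rank one with this fibre. Its Galois representation is irreducible near $0$, hence its classical points have cuspidal base change. For $t>0$ they are unramified at $p$, because they have Iwahori fixed vectors and their slopes differ by more than one. The inertial type is constant in a family, and the monodromy does not degenerate at a pure specialization \cite{Sa}. This gives the last assertion.
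\end{proof}

By a \emph{family} we mean an isobaric sum of such $A_t$ whose exponents are congruent modulo $\Z$ and are distinct for large $t$. In the linear case we allow only one summand. We list the exponents in the order which is decreasing for large $t$, and this defines the weight $\kappa_t$. The family is \emph{classical} at $t\in h\BN$ if the list is strictly decreasing there. An \emph{eigenclass} is a cohomology class over the disc with the spherical Hecke eigenvalues of the family.

\begin{lem}\label{eigen}
A family that is classical at $0$ has an eigenclass $\Phi$ with $\Phi(0)\neq0$.
\end{lem}

\begin{proof}
Localize the perfect complex at the eigenvalues at $0$. By the control theorem its fibre at $0$ has no cohomology below our degree. In the linear case this holds because eigenvalues of a cuspidal representation occur only in cuspidal cohomology. So the cohomology in our degree is torsion free, and its reduction modulo $t$ injects into that of the fibre. The eigenvalues of the family occur in this degree for all large $t\in h\BN$, hence they occur generically. Divide a nonzero eigenclass by the largest possible power of $t$.
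\end{proof}

\subsection{The Petersson pairing}

In the rest of this section we consider the unitary case. Put $\kappa^*:=-w_0\kappa$. Pair $\CD_\kappa$ with $\CD_{\kappa^*}$ by the equivariant kernel on $G_0\times G_0$ that is supported on $\{g^{-1}g'\in B_0w_0B_0\}$ and equals $1$ at $(1,w_0)$. Summing over the class set gives a Hecke equivariant pairing $\la\,,\ra$ between $\mathcal M$ and the module $\mathcal M^*$ of weight $\kappa_t^*$.

\begin{lem}\label{perfect}
This pairing is perfect.
\end{lem}

\begin{proof}
We may assume that the tame level is neat, and work modulo the maximal ideal of $\CO$. There both modules are ordinary parts of spaces of forms of Iwahori level. The pairing is the standard perfect pairing composed with the Hecke operator $T_{w_0}$. Let $T_\tau$ be the operator defining the ordinary part, where $\tau$ is a regular cocharacter expanding the unipotent radical. Lengths add in the factorizations
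\[
T_\tau=T_{\tau w_0}T_{w_0},\qquad T_{w_0\tau w_0}=T_{w_0}T_{\tau w_0}.
\]
So $T_{w_0}$ maps the ordinary part for $T_\tau$ isomorphically onto that for $T_{w_0\tau w_0}$. The latter operator is the transpose of an operator of the first kind, and the lemma follows.
\end{proof}

\begin{dfn}
A family $A_t$ is \emph{isolated} at $t_0$ if near $t_0$ there are eigenclasses $\Phi$ of $A_t$ and $\Phi^\vee$ of $A_t^\vee$ with $\la\Phi,\Phi^\vee\ra(t_0)\neq0$.
\end{dfn}

By Lemma \ref{perfect}, this holds if near $t_0$ the module $\mathcal M$ has a nonzero Hecke direct summand consisting of eigenclasses. In particular, a family is isolated wherever it is classical, since the generalized eigenspace there is a line.

\subsection{Endoscopic families at a non-dominant weight}

Let $A_t\boxplus A'_t$ be a family with two summands. The order of its exponents induces filtrations on $r(A)$ and $r(A')$ at each $w\mid p$. The filtered maps make $\Hom(r(A'),r(A))$ a Greenberg representation of weight zero.

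\begin{prp}\label{isol}
Assume that $A$ and $A'$ have different ranks and no common exponent, and that $r(A)$ and $r(A')$ are irreducible over $K(\mu_{p^\infty})$. If $\Sel(\Hom(r(A'),r(A)))=0$, then $A_t\boxplus A'_t$ is isolated at $0$.
\end{prp}

\begin{proof}
Let $\mathbb T$ be the algebra of endomorphisms of $\mathcal M$ generated by the spherical operators and the operators at $p$. It is finite and flat over the disc. It is reduced, because it acts semisimply at all large $t\in h\BN$. Our family is a component of its spectrum which maps isomorphically to the disc. Let $o$ be its point above $0$. It suffices to show that no other component contains $o$.

Let $\CV$ be the generic Galois representation on the normalization of a component through $o$. It has flags interpolating \eqref{flag}, and the graded characters are distinct at $o$. By Lemma \ref{ribet} and the hypothesis on the Selmer group, $\CV$ is reducible. So it is the sum of a deformation $\CV_1$ of $r(A)$ and a deformation $\CV_2$ of $r(A')$. Each is conjugate self-dual, as their ranks differ.

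Compare $\CV_1$ with the pull-back of $r(A_t)$ over the completed local ring at $o$. If they are not isomorphic, then the first order at which they differ gives a nonzero class in $\oH^1(K^+,\Ad\,r(A))$. At $w\mid p$ both deformations have flags, and their graded characters agree on inertia because both have weight $t$. So the class comes from the Borel subalgebra $\mathfrak b$ and is unramified in $\mathfrak b/\mathfrak n$. On inertia the graded pieces of $\mathfrak n$ are positive powers of $\epsilon$, so $\oH^1(K_w,\mathfrak n\otimes B_{\rm dR}^+)=0$. Hence the class is de Rham. By purity it lies in $\oH^1_f(K^+,\Ad\,r(A))$. This group vanishes when $r(A)$ is irreducible over $K(\mu_{p^\infty})$, by Thorne's theorem \cite{Th}.

Thus $\CV_1\cong r(A_t)$, and likewise $\CV_2\cong r(A'_t)$. This determines all eigenvalues, including those at $p$. So the component is the given one.
\end{proof}

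\section{Modular symbols in families}\label{sec:ms}

\subsection{Definition and classical values}

Let $\mathsf G:=\mathsf G_{m+1}\times\mathsf G_m$, with diagonal subgroup $\dot{\mathsf G}:=\mathsf G_m$. Put
\[
\gamma:=\Big(1+\sum_{i\leq m}E_{m+1,i},\ w_0\Big).
\]
The map $(\dot g,b)\mapsto\dot g\gamma b$ is an open immersion over $\Z$ from $\GL_m$ times the Borel subgroup to $\GL_{m+1}\times\GL_m$. Fix a finite $\rc$-stable set $S$ of split places prime to $p$ that contains the places dividing $\mathrm{disc}(K)$ and all tame ramification under consideration.

Let $\tau$ be a $p$-adic automorphic character of $\mathsf G_1$. In the unitary case we identify it with its base change. Define a function on $G_0$, supported on $\dot G_0\gamma B_0$, by
\[
f_{\kappa,\tau}(\dot g\gamma b):=\tau(\det\dot g)\kappa(b).
\]

\begin{dfn}
Let $\Phi\in\oH(\kappa)$, and let $g$ be an element of $\mathsf G$ at the places in $S$. The modular symbol $\SM(g\Phi,\tau)$ is obtained by pulling $g\Phi$ back to $\dot{\mathsf G}$, integrating $f_{\kappa,\tau}$, multiplying by $\tau\circ\det$, and pairing with the fundamental class.
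\end{dfn}

For fixed tame ramification it is a bounded measure in $\tau$. It is continuous in the weight when $\Phi$ varies in a family. The twists by $\mu$ suppressed in Section \ref{ssec:par} are compensated in $\tau$, and $\tau$ is called algebraic if it is so after this compensation.

Let $A$ and $B$ be families of ranks $m+1$ and $m$. Put $\Phi:=\Phi_A\otimes\Phi_B$ for eigenclasses $\Phi_A$ and $\Phi_B$.

\begin{lem}\label{class}
Consider a point at which both families are classical and $\Phi\neq0$. Let $\tau$ be an algebraic character, possibly ramified at $p$, which is unitary and such that the exponents of $A$ and $(B\otimes\tau)^\vee$ interlace. Then $\SM(g\Phi,\tau)\neq0$ for some $g$ if and only if $\oL(\frac12,A\times B\times\tau)\neq0$.
\end{lem}

\begin{proof}
The function $f_{\kappa,\tau}$ is locally algebraic, so $\SM$ is the classical period of a vector in $A\boxtimes B$ or in its descent. By \cite{JPSS} and by the Ichino-Ikeda formula \cite{BPCZ} respectively, it is nonzero exactly when the central value is nonzero and no local invariant functional kills the vector.

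The archimedean condition holds by \cite{Su} in the linear case, and by the branching law in the unitary case. At $S$ it holds for some $g$. At $p$ the representation is an irreducible unitary principal series. The nearly ordinary vector is the generalized function supported at the base point of the flag variety, in a suitable induced model \cite{LS}. The vector used by $\SM$ is its average against $\tau$ over $\dot G_0\gamma$. This is a function supported on a compact part of the open $\dot{\mathsf G}(\Q_p)$-orbit. The integral over the open orbit converges for unitary data \cite[Proposition 1.4]{LLSS}, so it spans the space of invariant functionals. It is clearly nonzero on this function.
\end{proof}

\subsection{The factor at infinity for definite groups}

Let $V=V_\alpha\otimes V_\beta^\vee$ be an irreducible representation of $\GL_{m+1}\times\GL_m$, with interlacing highest weights $\alpha$ and $\beta$. Let $v$ be a highest weight vector. Let $\lambda_V$ be the $\GL_m$-invariant functional with $\lambda_V(\gamma v)=1$. Pair $V$ with $V^\vee$ so that $\la v,w_0v^\vee\ra=1$. Write $a_i$ and $b_j$ for the entries of $\alpha+\rho$ and $\beta+\rho$.

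\begin{lem}\label{arch}
For a constant $c_m\neq0$ depending only on $m$,
\[
\frac{\la\lambda_V,\lambda_{V^\vee}\ra}{\dim V}=\pm c_m\,\frac{\prod_{i,j}(\abs{a_i-b_j}-\frac12)!}{\prod_{i<j}(a_i-a_j)!\ \prod_{i<j}(b_i-b_j)!}.
\]
Up to a constant, the right hand side is the archimedean factor of $\oL(\frac12)/\oL(1,\Ad)$ in the Ichino-Ikeda formula.
\end{lem}

\begin{proof}
The integral points of the open orbit form a single double coset under integral points. So changing the integral base point changes $\lambda_V$ by a sign. Applying this to the inverse transpose, we get $\la\lambda_V,\lambda_{V^\vee}\ra=\pm\lVert\lambda_V\rVert^2$ for the invariant hermitian norm with $\lVert v\rVert=1$.

Put $l_i:=\alpha_i-i$, $l'_i:=\beta_i-i$ and $k_i:=\alpha_i-\beta_i$. View $\lambda_V$ as a map $V_\alpha\to V_\beta$. It sends $\zeta:=\prod_i(E_{m+1,i}^{k_i}/k_i!)\,v_\alpha$ to a highest weight vector of norm one.

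Let $\zeta'=z_1^{k_1}\cdots z_m^{k_m}v_\alpha$ be the $\GL_m$-highest Gelfand-Tsetlin vector of \cite[Section 2]{Mo}. The lowering operator $z_i$ equals $E_{m+1,i}\prod_{i<j\leq m}(E_{ii}-E_{jj}+j-i)$ plus terms that begin with some $E_{i'i}$, $i<i'\leq m$. Such an $E_{i'i}$ commutes with $E_{m+1,j}$ for $j\leq i$. Hence, modulo the image of the lower nilpotent subalgebra of $\mathfrak{gl}_m$,
\[
\zeta'\equiv P\zeta,\qquad P:=\prod_{i\leq j\leq m}\frac{(l_i-l'_j)!}{(l'_i-l'_j)!}.
\]
By \cite[Proposition 2.4]{Mo},
\[
\lVert\zeta'\rVert^2=PQ,\qquad Q:=\prod_{i<j\leq m+1}\frac{(l_i-l_j-1)!}{(l'_i-l_j-1)!}.
\]
Thus $\lVert\lambda_V\rVert^2=\dim V_\beta\cdot P/Q$. Weyl's formula for $\dim V_\alpha$ now gives the first assertion. The factorials are the required values of the gamma function. The powers of $2\pi$ cancel up to a constant, because interlacing gives $\sum_{i,j}\abs{a_i-b_j}=\sum_{i<j}(a_i-a_j)+\sum_{i<j}(b_i-b_j)$.
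\end{proof}

\subsection{Limits of L-values}

Give each family a base point $t_0\in h\BN$, at which it need not be classical. Write $A^{(N)}:=A_{t_0+N}$, where $N=hp^i$ and $i\to\infty$. Boundedness always refers to $\abs{\,\cdot\,}_p$ and to large $N$.

\begin{prp}\label{limit}
Let $\tau$ be algebraic and unramified outside $S$, with $\abs\tau=\abs{\,\cdot\,}^s$ and $s\geq0$. Assume that $\tau$ is balanced for $A^{(N)}\boxtimes B^{(N)}$, and that all gaps in the interlacing inequalities tend to infinity.

\noindent (a) In the linear case there are scalars $\omega_N(\Phi_A)$ and $\omega_N(\Phi_B)$, each depending only on $N$ and the indicated class, with the following property. The sequence
\[
\omega_N(\Phi_A)\,\omega_N(\Phi_B)\,\oL^S(\tfrac12,A^{(N)}\times B^{(N)}\times\tau)
\]
is bounded, and it is bounded away from zero if and only if $\SM(g\Phi,\tau)\neq0$ at the base point for some $g$.

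\noindent (b) In the unitary case put
\[
\CC_N:=\frac{\oL^S(\frac12,A^{(N)}\times B^{(N)}\times\tau)}{\oL^S(1,A^{(N)},\Ad)\,\oL^S(1,B^{(N)},\Ad)}.
\]
This sequence is bounded if both families are isolated at their base points. It is bounded away from zero if $\SM(g\Phi,\tau)\SM(g'\Phi^\vee,\tau^{-1})\neq0$ at the base point, for some $g,g'$ and some eigenclasses $\Phi$ and $\Phi^\vee$ of the pair and of its contragredient.
\end{prp}

\begin{proof}
\emph{The place $p$.} On its support, $f_{\kappa,\tau}$ agrees with the polynomial $g\mapsto\lambda(gv_\kappa)$, where $\lambda$ is the equivariant functional with $\lambda(\gamma v_\kappa)=1$. This polynomial is integral, and it vanishes along the boundary divisors of the open orbit to orders given by the gaps. So the two functions differ on $G_0$ by a quantity tending to zero. Consequently $\SM(g\Phi,\tau)$ at the base point is the limit of the classical modular symbols $\SM_N(g)$ of the classes $\Phi_N^{\rm sph}$.

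In the same way the kernel of the pairing in Lemma \ref{perfect} is approximated by $\la gv_\kappa,g'v_{\kappa^*}\ra$. So $\la\Phi,\Phi^\vee\ra$ at the base point is the limit of the classical pairings $P_N$ of the spherical classes.

\emph{The places in $S$.} By Lemma \ref{fam}, the local components are induced representations whose unramified parameters $u_N$ are unitary and converge $p$-adically to the unitary parameters $u$ at the base point. Take the newvector to be a constant section of these induced representations. Its Whittaker function is a Laurent polynomial in the parameters. The Rankin-Selberg integral $Z(g)$ of its translate by $g$ is a rational function of them, and it is regular at unitary parameters by absolute convergence \cite{JPSS}.

The same holds for the integral $I(g,g')$ of the matrix coefficient of two translates, divided by the pairing of the two newvectors. Indeed, the matrix coefficient integral is a product of two Rankin-Selberg integrals \cite[Proposition 4.10]{Zh}. Therefore $Z_N(g)$ and $I_N(g,g')$ converge $p$-adically to their values at $u$. These values are nonzero for suitable $g$ and $g'$.

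\emph{The linear case.} Fix a generator of the bottom degree cohomology at infinity for the trivial coefficient system. Move it to the weight at hand by the translation map of \cite[Proposition 2.1]{LLS}. Its tensor product with the above Whittaker newvectors spans the relevant space of classes of level $G_0$. Define $\omega_N(\Phi_A)$ to be the coordinate of $\Phi_{A,N}^{\rm sph}$ in this basis. Inverting the Whittaker character amounts to conjugating by a diagonal matrix of signs, and changes this coordinate by a sign only.

The archimedean period relation of \cite{LLS}, in the form given in \cite[Section 8.2]{LS}, states that the archimedean modular symbol is the archimedean L-factor times a fourth root of unity times a nonzero constant $c$ independent of the weight. It uses a functional normalized at an integral point of the open orbit \cite[Lemma 1.1]{LLSS}, and this functional is $\pm\lambda$. Hence, up to a root of unity,
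\[
\SM_N(g)=c\,\omega_N(\Phi_A)\,\omega_N(\Phi_B)\,\oL^S(\tfrac12,A^{(N)}\times B^{(N)}\times\tau)\,Z_N(g).
\]
This proves (a).

\emph{The unitary case.} Apply the Ichino-Ikeda formula \cite{BPCZ}, which covers isobaric parameters, to the scalar forms whose archimedean vectors are the invariant functionals. By Schur orthogonality their Petersson product is $P_N$ times the product over the real places of the quantities in Lemma \ref{arch}. We get
\[
\SM_N(g)\,\SM^\vee_N(g')=\pm c\,\CC_N\,P_N\,I_N(g,g'),
\]
with $c\neq0$ independent of $N$. The sequences $\SM_N$, $\SM_N^\vee$, $P_N$ and $I_N$ converge. If both families are isolated, we can arrange that $P_N$ and $I_N$ have nonzero limits. Both assertions of (b) follow.
\end{proof}

\section{Nonvanishing of Rankin-Selberg twists}\label{sec:pf}

We retain the assumptions of Theorem \ref{main}. Choose an admissible field $K$ whose places are split above every prime at which $\Pi_{n+1}$, $\Pi_n$ or $\mu$ ramifies. By assumption (c), base change to subfields of $\Q^{\rm ab}$ preserves cuspidality and irreducibility.

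\subsection{Five families}

Consider the representation $W:=\Hom(r(\Pi_n^\vee\otimes\mu),r(\Pi_{n+1}))$ of $G_\rk$. At each place above $p$, merge the two flags alternately, beginning with $r(\Pi_{n+1})$, and let $W^+_w$ be the space of filtered maps. It has dimension $n(n+1)/2$, so $d(W)=0$. Apply Proposition \ref{twist} over $\rk$ to the twists of $W$ by all characters of $\mathrm{Gal}(K/\rk)$. We obtain $\vartheta=\phi^j\chi$ such that the Selmer group of $W\vartheta$ over $K$ vanishes. We take $j$ large and such that $\phi^j$ is unramified at $p$. Then
\[
\pi:=(\Pi_{n+1})_K,\qquad\pi':=(\Pi_n^\vee\otimes\mu\vartheta^{-1})_K
\]
are blocks without a common exponent. The exponents of $\pi'$ are $a'_r=b_r+\frac12-j$.

By Lemma \ref{fields} and cyclic automorphic induction \cite{AC}, there are blocks $\sigma$, $\sigma'$, $\sigma''$, each induced from a character of an admissible field, with respective exponents
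\[
(b_1,\dots,b_n),\qquad(b_1-1,\dots,b_{n-1}-1),\qquad(b_n-1).
\]
Apply Proposition \ref{std} over each of these three fields, to the base changes of $\pi$ and $\pi'$ twisted by the inverse of the inducing character and by the appropriate powers of $\phi$. Every value of $r_v$ occurs a multiple of $[K^+:\Q]$ times, so the parity condition holds. After modifying the inducing characters we may thus assume the following. For all but finitely many finite order characters $\nu$ of $\Gamma_\rk$, we have $\oL(\frac12,X\times Y^\vee)\neq0$ for each of the pairs $(X,Y)$ in the list
\begin{equation}\label{four}
\begin{gathered}
(\pi,\ \sigma\nu),\qquad(\pi',\ \sigma'\phi^{1-j}\nu),\\
(\pi,\ (\sigma'\boxplus\sigma'')\phi\nu),\qquad((\sigma\boxplus\sigma'')\phi^{1-j}\nu,\ \pi').
\end{gathered}
\end{equation}
In each of these four pairs the exponents interlace.

By Lemma \ref{fam} we deform the five blocks into families with the following exponents:
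\[
\begin{array}{lll}
\pi_t:&a_r-4rt&(0\leq r\leq n),\\
\sigma_s:&b_r-(4r-3)s&(1\leq r\leq n),\\
\pi'_t:&a'_r-(4r-2)t&(1\leq r\leq n),\\
\sigma'_s\boxplus\sigma''_s:&b_r-1-(4r-1)s&(1\leq r\leq n).
\end{array}
\]
When $t$ is large and $s-t$ is bounded, these $4n+1$ numbers decrease in the repeating pattern $\pi,\ \sigma,\ \pi',\ \sigma'\boxplus\sigma''$, with all gaps equal to $t+O(1)$.

\subsection{The base point}

All families occurring in \eqref{four}, and their contragredients, are classical at $0$. Choose eigenclasses as in Lemma \ref{eigen}. For the first row of \eqref{four} we use the linear case, with classes
\[
\Phi_\pi,\quad\Phi_{\sigma^\vee},\quad\Phi_{\pi'^\vee},\quad\Phi_{\sigma'}.
\]
For the second row we use the unitary case, with classes for each pair and for its contragredient. This gives six modular symbols. We regard them as functions of $(t,s)$ and of a character $\nu$ of $\Gamma_\rk$ which twists $\sigma$, $\sigma'$ and $\sigma''$ simultaneously.

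By Lemma \ref{class}, after suitable translations at $S$, each of the six is a nonzero measure in $\nu$ at $t=s=0$. Each therefore has finitely many zeros. Choose a power $\nu_0$ of $\phi$, unramified at $p$, at which none of them vanishes. By continuity they remain nonzero at $(t,s)=(0,s_0)$ for all $s_0\in h\BN$ that are $p$-adically small. Fix such an $s_0$, large enough that
\[
\Sigma_s:=\sigma_s\boxplus\sigma'_s\boxplus\sigma''_s
\]
is classical at $s_0$. The base points are now $t=0$ and $s=s_0$.

\subsection{Proof of Theorem \ref{main}}

In this subsection $\pi$ and $\pi'$ stand for the members at $t=N$. Likewise $\sigma$, $\sigma'$, $\sigma''$ and $\Sigma$ stand for the members at $s=s_0+N$, twisted by $\nu_0$. Write
\[
[X,Y]:=\oL^S(\tfrac12,X\times Y^\vee),\quad\{X,Y\}:=\oL^S(1,X\times Y^\vee),\quad\{X\}:=\oL^S(1,X,\Ad),
\]
and $\CC(X,Y):=[X,Y]/(\{X\}\{Y\})$. The first two symbols are symmetric, by conjugate self-duality, and multiplicative in each variable. Moreover $\{X\boxplus Y\}=\{X\}\{Y\}\{X,Y\}$. Expanding both sides, we obtain the identity
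\begin{equation}\label{key}
\begin{aligned}
&\{\pi,\pi'\}\cdot\{\sigma,\sigma'\}\cdot\CC(\pi\boxplus\pi',\Sigma)\\
&\qquad=\{\sigma''\}\cdot[\pi,\sigma]\cdot[\pi',\sigma']\cdot\CC(\pi,\sigma'\boxplus\sigma'')\cdot\CC(\sigma\boxplus\sigma'',\pi').
\end{aligned}
\end{equation}
Here $\{\sigma''\}$ is the value at $1$ of the L-function of the quadratic character of $K/K^+$. It is nonzero and independent of $N$.

Multiply \eqref{key} by $\omega_N(\Phi_\pi)\,\omega_N(\Phi_{\sigma^\vee})\,\omega_N(\Phi_{\pi'^\vee})\,\omega_N(\Phi_{\sigma'})$. On the right we distribute these scalars over $[\pi,\sigma]$ and $[\pi',\sigma']$. On the left we distribute the same scalars over $\{\pi,\pi'\}$ and $\{\sigma,\sigma'\}$. All seven pairs in \eqref{key} interlace with gaps tending to infinity. So Proposition \ref{limit} applies to each of them, with $\tau=\abs{\,\cdot\,}^{1/2}$ for the two values at $1$. It gives the following.
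\begin{itemize}
\item Every factor on the right is bounded away from zero, by the choice of the base point.
\item The sequence $\omega_N(\Phi_{\sigma^\vee})\,\omega_N(\Phi_{\sigma'})\,\{\sigma,\sigma'\}$ is bounded.
\item The sequence $\CC(\pi\boxplus\pi',\Sigma)$ is bounded. Indeed, $\Sigma_s$ is classical at $s_0$, and $\pi_t\boxplus\pi'_t$ is isolated at $0$ by Proposition \ref{isol} and the choice of $\vartheta$.
\end{itemize}
It follows that $\omega_N(\Phi_\pi)\,\omega_N(\Phi_{\pi'^\vee})\,\{\pi,\pi'\}$ is bounded away from zero. By Proposition \ref{limit}(a), for some $g$ the measure
\[
\tau\mapsto\SM\big(g(\Phi_\pi(0)\otimes\Phi_{\pi'^\vee}(0)),\,\tau\big)
\]
is nonzero at $\abs{\,\cdot\,}^{1/2}$.

We now restore $\mu$ to the notation. The two classes belong to the base changes of $\Pi_{n+1}$ and $\Pi_n\otimes\vartheta$, and the measure is nonzero at $\abs{\,\cdot\,}^{1/2}\mu^{-1}$. This character comes from $\rk$. Hence the push-forward of the measure to a ray class group of $\rk$ of conductor $\mathfrak fp^\infty$ is nonzero, for a suitable $\mathfrak f$ supported below $S$. On each connected component of the character variety of that group, the characters $\vartheta^{-1}\chi$ with $\chi$ of finite order are Zariski dense. So the measure is nonzero at infinitely many of them. For each such $\chi$, Lemma \ref{class} gives
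\[
\prod_{\xi\in\widehat{\mathrm{Gal}(K/\rk)}}\oL(\tfrac12,\Pi_{n+1}\times\Pi_n\times\chi\xi)\neq0.
\]
Every factor is the value of an entire function, so the factor with $\xi=1$ is nonzero. This proves Theorem \ref{main}. \qed

\subsection{Proofs of the corollaries}

For Corollary \ref{cor1}, take $\chi$ as in Theorem \ref{main}, and let $\varepsilon$ be its restriction to the local units away from $\ell$. Since $\Pi_\ell$ is tempered and unramified, the modifying factor at $\ell$ in \cite{LS} is, up to sign, a product of $\gamma$-factors of unitary characters at $\frac12$ divided by a finite L-value. It is therefore nonzero, and the interpolation formula of \cite{LS} gives $\mathscr L_\Pi(\chi)\neq0$.

For Corollary \ref{cor2}, the symmetric powers are automorphic by \cite{NT}. Their base changes to $\rk$ are cuspidal and conjugate self-dual of weight zero, so (a) holds. The good ordinary primes of an elliptic curve without complex multiplication have density one, so (b) holds for some odd prime $p$ split in $\rk$. By the theorems of Serre and Faltings, the image of $\mathrm{Gal}(\overline\Q/\Q^{\rm ab})$ on the two Tate modules is Zariski dense in $\mathrm{SL}_2\times\mathrm{SL}_2$. This gives (c), and Theorem \ref{main} applies. \qed

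\end{document}
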